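\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[all]{xy}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}
\newtheorem{cons}[thm]{Construction}
\newtheorem{scenario}[thm]{Scenario}
\newtheorem{warn}[thm]{Warning}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\dimtrg}{dim.trg}
\DeclareMathOperator{\trc}{tr.c}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cl}{cl}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\BB}{\mathbf{B}}

\begin{document}

\title{Effective v-descent for diamonds}
\author{Claude}
\date{Autonomous unpublished manuscript}
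\maketitle

\begin{abstract}
We prove that diamonds satisfy effective descent for the v-topology. We also show that the maps for which $Rf_!$ is constructed in \cite{ECoD}, and the cohomologically smooth maps, can be recognized v-locally on the target without any side conditions.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Context and motivation}

A diamond is the quotient of a perfectoid space of characteristic $p$ by a pro-\'etale equivalence relation. Diamonds have the place in $p$-adic geometry that algebraic spaces have in algebraic geometry. One basic virtue of algebraic spaces, which goes back to Artin, is that they glue in the fppf topology \cite[Tag 0ADV]{Stacks}. In perfectoid geometry most arguments begin by passing to a cover for the v-topology, in which every surjection of affinoids is a cover. This leads to the following problem.

\begin{prob}\label{problem}
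Let $S'\to S$ be a v-cover of perfectoid spaces, and let $X$ be a v-sheaf over $S$ such that $X\times_S S'$ is a diamond. Is $X$ a diamond?\footnote{It is essential that the cover of $X$ is pulled back from $S$. Every small v-sheaf has some v-cover by a diamond.}
\end{prob}

In his foundational paper \cite{ECoD}, Scholze gives a positive answer for pro-\'etale covers \cite[Proposition 13.2]{ECoD}. For v-covers he proves effective descent in three special situations \cite[\S 9]{ECoD}: affinoid perfectoid spaces over a totally disconnected base, separated pro-\'etale spaces over a strictly totally disconnected base, and separated \'etale spaces. The general case is left open, and this shows in later statements. Local spatiality of a quasiseparated map can be checked v-locally, but only if the map is already known to be representable in diamonds \cite[Proposition 13.4(v)]{ECoD}. Cohomological smoothness of a separated map can be checked v-locally, but only if the map is already known to be representable in locally spatial diamonds and locally of finite $\dimtrg$ \cite[Proposition 23.15]{ECoD}. The main representability criterion \cite[Theorem 12.18]{ECoD} takes as input a supply of quasi-pro-\'etale points, and does not explain how to find them from points over a larger field.

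To our knowledge, Problem \ref{problem} has remained open even when $S'\to S$ is an extension of algebraically closed fields and $X\times_SS'$ is spatial. In Berkovich geometry, Conrad and Temkin \cite{CT} descend many properties along extensions of the ground field, but there the object downstairs is an analytic space from the outset.

Here we answer Problem \ref{problem} affirmatively, with no hypothesis on $X$, and we remove the a priori assumptions on representability and dimension from the two results just quoted.

\subsection{Main results}

\begin{defn}
A property of maps of small v-stacks is \emph{v-local on the target} if, for every map $f:X\to Y$ and every surjection of small v-stacks $Y'\to Y$, the map $f$ has the property exactly when its base change $f':X\times_YY'\to Y'$ does.
\end{defn}

Fix a prime $\ell\neq p$ and an integer $d\geq0$.

\begin{thm}\label{mainthm}
Each of the following properties of a map $f$ of small v-stacks is v-local on the target.
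\begin{enumerate}
\item[(1)] $f$ is representable in diamonds.
\item[(2)] $f$ is representable in spatial diamonds (resp.\ quasiseparated and representable in locally spatial diamonds).
\item[(3)] $f$ is representable in diamonds, and $\dimtrg f\leq d$.
\item[(4)] $f$ is compactifiable, representable in locally spatial diamonds, and locally of finite $\dimtrg$.
\item[(5)] $f$ is separated and $\ell$-cohomologically smooth in the sense of \cite[\S 23]{ECoD}.
\end{enumerate}
In particular, $S\mapsto\{\text{diamonds over }S\}$ is a stack for the v-topology.
\end{thm}

The maps in (4) are those for which \cite{ECoD} defines $Rf_!$ and $Rf^!$. Quasiseparatedness cannot be dropped from (2); see Warning \ref{doubled}. Part (1) shows for instance that every v-torsor under a group diamond is a diamond. Parts (2) and (5) give the expected description of Artin v-stacks by presentations.

\begin{cor}\label{groupoids}
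A small v-stack is an Artin v-stack in the sense of \cite[Definition IV.1.1]{FS} if and only if it is the v-stack quotient of a groupoid $R\rightrightarrows U$ in locally spatial diamonds whose source and target maps are separated and cohomologically smooth.
\end{cor}

Our method also removes the spatiality hypothesis from Scholze's criterion \cite[Theorem 12.18]{ECoD}. Together with descent, this makes representability of a quasiseparated map a condition on its geometric fibers, each of which may be computed over a field of our choosing.

\begin{thm}\label{pointwise}
\emph{i.} Let $X$ be a quasiseparated small v-sheaf. If every point of $|X|$ lies in the image of a quasi-pro-\'etale map from a perfectoid space, then $X$ is a diamond.

\emph{ii.} Let $f:X\to Y$ be a $0$-truncated quasiseparated map of small v-stacks. If every point of $|Y|$ lies in the image of a geometric point $y\to Y$ such that $X\times_Yy$ is a diamond, then $f$ is representable in diamonds.
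\end{thm}

Both parts fail without quasiseparatedness (Warning \ref{nonqs}), in contrast with Theorem \ref{mainthm}(1).

Let us explain the idea behind Theorem \ref{mainthm}(1). We may suppose that $S$ is strictly totally disconnected, with pseudouniformizer $\varpi$. Given a map $T\to X$ from another such space, we must factor it as $T\to U\to X$ with $U\to X$ quasi-pro-\'etale. Informally, the functions on $U$ should be the functions on $T$ which are \emph{algebraic over $X$}: modulo any power of $\varpi$, they take finitely many values on each quasicompact piece of a fiber of $T\to X$. After base change to $S'$ there are many such functions, and if $S'\to S$ had a section we could pull them back.

Two difficulties stand in the way. There is usually no section: if we embed $S'$ in an infinite-dimensional ball over $S$, then only its open neighborhoods have sections, and a presentation of $X\times_SS'$ has no reason to extend to any of them. Moreover, a section of a neighborhood respects only finitely many conditions on a function, while algebraicity consists of infinitely many. We deal with these difficulties in the following steps.

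\begin{enumerate}
\item[(1)] We express algebraicity modulo a fixed power of $\varpi$ as a pigeonhole condition: among any $N$ points of a fiber, two give congruent values. This is a single condition on an $N$-fold fiber product, and it is open in the constructible topology.
\item[(2)] We prove a transfer principle: a function defined over $S'$ can be replaced by a function defined over $S$ while preserving finitely many conditions of this kind.
\item[(3)] We show that an approximately algebraic function on $T$ is close, after base change, to an exactly algebraic one. Applying (2) to the latter gives a better approximation on $T$, and the process converges.
\item[(4)] A further use of (2) shows that the resulting functions separate enough points to define $U$.
\end{enumerate}

Theorem \ref{mainthm}(3) needs a separate argument about valued fields. Topological transcendence degree is delicate in characteristic $p$, where it is not even additive in towers \cite{Tem}. We descend topological generators using a chain condition and the Baire category theorem.

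\subsection{Comments and conventions}

Several of our techniques have precedents. Approximating a v-cover by open subsets of balls, which have sections, is a device from \cite[\S 9]{ECoD}. Lemma \ref{perturb} uses perturbations in the sense of Temkin \cite[\S 3]{Tem}. The transfer principle is a version in families of the fact that a type over a model is finitely satisfiable in that model, and Lemmas \ref{onevariable} and \ref{countable} reflect the stability of algebraically closed metric valued fields \cite{BY14}. The only model theory we actually use is Robinson's theorem \cite{Rob}. The approximation argument in Section \ref{secpointwise} follows the pattern of Michael's zero-dimensional selection theorem \cite{Mic}. Testing a ground field extension at a sufficiently generic point, as in Section \ref{endgame}, is also the method of \cite{CT}.

All perfectoid spaces have characteristic $p$, and our terminology is that of \cite{ECoD}. A \emph{geometric point} is a space $\Spa(C,C^+)$ with $C$ a complete algebraically closed nonarchimedean field and $C^+$ an open bounded valuation subring. We abbreviate $\Spa(C,\OO_C)$ to $\Spa C$. The $N$-fold fiber power of $E\to Y$ is written $E^{N/Y}$. For any set $I$, we write $\BB^I$ for the v-sheaf $Y\mapsto\OO^+(Y)^I$. If $Y$ is affinoid perfectoid then so is $Y\times\BB^I$, and it is the limit of the spaces $Y\times\BB^{I_0}$ over finite subsets $I_0\subset I$.

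We use without comment that the constructible topology of a spectral space is compact Hausdorff, with the pro-constructible sets as its closed sets. We also use that a quasicompact generalizing subset is the intersection of its quasicompact open neighborhoods.

\section{Statement of the descent theorem}

\subsection{Recollections}

We collect the results of \cite{ECoD} which are used repeatedly.

\begin{enumerate}
\item[(R1)] Every affinoid perfectoid space has an affinoid pro-\'etale v-cover by a strictly totally disconnected space. If $T$ is strictly totally disconnected, then so is every quasicompact separated pro-\'etale space over $T$, and every pro-constructible generalizing subset of $|T|$ underlies such a space. Over $\Spa C$, these spaces are the $\underline{\Sigma}\times\Spa C$ with $\Sigma$ profinite \cite[Lemmas 7.6, 7.18, 7.19]{ECoD}.

\item[(R2)] For small v-stacks, the map $|X\times_ZY|\to|X|\times_{|Z|}|Y|$ is surjective. A quasicompact map which is surjective on topological spaces is a v-cover. In particular, a map factors through a quasicompact injection as soon as it does so on topological spaces. A qcqs map of v-sheaves which is bijective on geometric points is an isomorphism \cite[Proposition 12.10, Lemmas 12.5, 12.11]{ECoD}.

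\item[(R3)] Fiber products of (locally) spatial diamonds are (locally) spatial. Maps between locally spatial diamonds are spectral and generalizing, and open subsheaves of locally spatial diamonds are locally spatial. A quasicompact subsheaf of a quasiseparated locally spatial diamond is a spatial diamond \cite[Propositions 11.19, 11.20, Corollary 11.29]{ECoD}.

\item[(R4)] A v-sheaf is a diamond if and only if it has a quasi-pro-\'etale v-cover by a perfectoid space \cite[Proposition 11.5]{ECoD}. By composing covers, one may equally ask for such a cover by a diamond, or by a disjoint union of strictly totally disconnected spaces.

\item[(R5)] The following properties are v-local on the target: quasicompact; quasiseparated; separated; separated and quasi-pro-\'etale; compactifiable \cite[Propositions 10.11, 22.3]{ECoD}.

\item[(R6)] A separated map of locally spatial diamonds is quasi-pro-\'etale if its base change to every $\Spa C$ is pro-\'etale \cite[Proposition 13.6]{ECoD}.
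\end{enumerate}

Subsheaves of affinoid perfectoid spaces are separated, and every map from a separated v-sheaf to a v-sheaf is separated. This accounts for the separatedness hypotheses in our applications of (R5) and (R6) to quasi-pro-\'etale maps.

Let $T$ be strictly totally disconnected, and let $c\in\pi_0T$. The component $T_c$ is a geometric point, and it is the intersection of its open and closed neighborhoods. The map $\OO^+(T)\to\OO^+(T_c)$ is surjective, since it is surjective modulo a pseudouniformizer and both sides are complete. Suppose that for each $c$ we have a function on $T$ satisfying some pointwise condition on a neighborhood of $T_c$. By choosing a finite partition of $\pi_0T$ and combining these functions using idempotents, we obtain one function which satisfies the condition everywhere. We refer to this as \emph{patching}.

\subsection{The main theorem}

\begin{defn}
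A map $T\to U$ of strictly totally disconnected spaces is \emph{tight} if it is surjective and induces a bijection $\pi_0T\to\pi_0U$.
\end{defn}

\begin{lem}\label{tight}
\emph{i.} Every map $T\to U_1$ of strictly totally disconnected spaces factors as a tight map $T\to U$ followed by a pro-\'etale map $U\to U_1$.

\emph{ii.} Let $Y\to X$ be a map from an affinoid perfectoid space to a diamond. Then there is a v-cover $T\to Y$ such that $T\to X$ factors as a tight map $T\to U$ followed by a quasi-pro-\'etale map $U\to X$.
\end{lem}

\begin{proof}
For i., let $U$ be the image of $T\to U_1\times\underline{\pi_0T}$. This image is pro-constructible and generalizing, so by (R1) it is strictly totally disconnected and pro-\'etale over $U_1$. The projection $U\to\underline{\pi_0T}$ shows that the surjection $\pi_0T\to\pi_0U$ is injective.

For ii., use (R4) and quasicompactness to find a strictly totally disconnected v-cover $T\to Y$ such that $T\to X$ lifts to a strictly totally disconnected space $U_1$ which is quasi-pro-\'etale over $X$. Then apply i.
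\end{proof}

\begin{cons}\label{subring}
Let $T=\Spa(A,A^+)$ be affinoid perfectoid. Let $B\subset A$ be a closed perfect subring which contains a pseudouniformizer of $A$ and its inverse. Then $B$ is a complete perfect Tate ring, hence perfectoid, and $B^+=B\cap A^+$ is a ring of integral elements. We define
\[
U_B=\mathrm{image}\bigl(T\to\Spa(B,B^+)\bigr),
\]
the image being formed in v-sheaves. By (R3), $U_B$ is a separated spatial diamond. The map $T\to U_B$ is a v-cover, and $T\times_{U_B}T=T\times_{\Spa(B,B^+)}T$ is affinoid perfectoid.
\end{cons}

\begin{scenario}\label{scenario}
We are given the following data.
\begin{enumerate}
\item[(1)] A strictly totally disconnected space $S$ with a pseudouniformizer $\varpi$, and a v-cover $S'\to S$ with $S'$ affinoid perfectoid.
\item[(2)] A small v-sheaf $X$ over $S$ such that $X'=X\times_SS'$ is a diamond.
\item[(3)] A map $T=\Spa(A,A^+)\to X$ with $T$ strictly totally disconnected.
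\end{enumerate}
Applying Lemma \ref{tight}.ii to $T\times_SS'\to X'$, we choose a commutative diagram
\[
\xymatrix{
T'\ar[r]^{h}\ar[d] & U'\ar[r] & X'\ar[r]\ar[d] & S'\ar[d]\\
T\ar[rr] && X\ar[r] & S
}
\]
in which $T'\to T\times_SS'$ is a v-cover, $h$ is tight, and $U'\to X'$ is quasi-pro-\'etale. Write $T'=\Spa(A',A'^+)$ and $U'=\Spa(B',B'^+)$.
\end{scenario}

Since $\OO$ and $\OO^+$ are v-sheaves, $A$ and $B'$ are closed subrings of $A'$, with $A^+=A\cap A'^+$ and $B'^+=B'\cap A'^+$. Their intersection is perfect and contains the image of $\OO(S)$, so Construction \ref{subring} applies to it. Our main technical result is the following.

\begin{thm}\label{technical}
In Scenario \ref{scenario}, put $B=A\cap B'$. Then $T\to X$ factors through $U_B$, and the map $U_B\to X$ is quasi-pro-\'etale.
\end{thm}

Let us deduce Theorem \ref{mainthm}(1). Suppose first that $S$, $S'$ and $X$ are as in Scenario \ref{scenario}. Since $X$ is small, it is covered by a set of strictly totally disconnected spaces $T$. The corresponding diamonds $U_B$ form a quasi-pro-\'etale v-cover of $X$, so $X$ is a diamond by (R4).

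Now let $f:X\to Y$ be a map which becomes representable in diamonds over a v-cover $Y'\to Y$. Then $f$ is $0$-truncated, because triviality of an automorphism can be checked on a v-cover. Given a diamond $Z\to Y$, choose a quasi-pro-\'etale v-cover $\coprod S_i\to Z$ with each $S_i$ strictly totally disconnected. Each $S_i\to Y$ lifts to $Y'$ over an affinoid v-cover of $S_i$, so $X\times_YS_i$ is a diamond by the previous paragraph. Therefore $X\times_YZ$ is a diamond by (R4). The converse, stability under base change, is clear.

\section{Specializing functions}

\subsection{Functions with finitely many values}

\begin{defn}
Let $E\to Y$ be a map of small v-sheaves with $Y$ affinoid perfectoid, and let $\pi$ be a pseudouniformizer on $Y$. A function $f\in\OO(E)$ is \emph{$\pi$-finite over $Y$} if there is an integer $N\geq 2$ with the following property. Whenever $e_1,\dots,e_N:\Spa(C,C^+)\to E$ are geometric points with the same composite to $Y$, there are indices $a\neq b$ such that
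\[
f(e_a)-f(e_b)\in\pi C^+.
\]
\end{defn}

Functions coming from a quasi-pro-\'etale space have this property, and for tight maps there is an approximate converse.

\begin{lem}\label{finite}
Let $E\to P\to Y$ be maps of small v-sheaves, with $E$ quasicompact, $Y$ affinoid perfectoid, and $P\to Y$ quasi-pro-\'etale. Then the pullback to $E$ of any $g\in\OO(P)$ is $\pi$-finite over $Y$, for every pseudouniformizer $\pi$ on $Y$.
\end{lem}

\begin{proof}
A geometric point lifts along a v-cover after being replaced by a geometric point which surjects onto it. So we may assume that $Y$ is strictly totally disconnected, and then $P$ is a perfectoid space pro-\'etale over $Y$. The image of $E$ lies in finitely many open subsets of $P$, each affinoid pro-\'etale over an affinoid open of $Y$. Every geometric point of $E$ maps into one of them. By the pigeonhole principle we may thus assume that $E=P=\varprojlim P_i$, with each $P_i$ affinoid and \'etale over $Y$.

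After changing $g$ by an element of $\pi\OO^+(P)$, we may assume that it comes from some $P_i$. The geometric fibers of the quasicompact \'etale map $P_i\to Y$ have bounded cardinality, and any $N$ exceeding the bound will do.
\end{proof}

\begin{prop}\label{rigidity}
Let $T\to U$ be a tight map, let $\varpi$ be a pseudouniformizer on $U$, and let $n\geq0$. If $f\in\OO(T)$ is $\varpi^{n+1}$-finite over $U$, then $f\in\OO(U)+\varpi^n\OO^+(T)$.
\end{prop}

\begin{proof}
Let $T_c=\Spa(L,L^+)\to U_c=\Spa(K,K^+)$ be corresponding components, and fix an absolute value defining the topology of $L$. Isometric $K$-embeddings $L\to M$ give maps $\Spa M\to T$ with the same composite to $U$. The next lemma therefore shows that $\dist(f|_{T_c},K)\leq|\varpi|^{n+1}$. Since $L^+$ contains all elements of absolute value less than $1$, there is some $k\in K$ with $f|_{T_c}-k\in\varpi^nL^+$.

Lift $k$ to $\OO(U)$. The inequality $|f-k|\leq|\varpi^n|$ then holds on an open neighborhood of $T_c$. As $T$ and $U$ have the same idempotents, these lifts can be patched on $U$.
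\end{proof}

\begin{lem}\label{perturb}
Let $K\subset L$ be complete algebraically closed nonarchimedean fields, let $f\in L$, and suppose that $0<r<\dist(f,K)$. For every $N$ there are a complete algebraically closed extension $M$ of $L$ and isometric $K$-embeddings $\sigma_1,\dots,\sigma_N:L\to M$ such that $|\sigma_a(f)-\sigma_b(f)|>r$ for all $a\neq b$.
\end{lem}

\begin{proof}
Choose $e_1,\dots,e_N\in K$ with distinct absolute values strictly between $r$ and $\dist(f,K)$. Then $|f+e_a-k|=|f-k|$ for every $k\in K$. Since polynomials over $K$ split into linear factors, $f\mapsto f+e_a$ defines an isometric $K$-automorphism of $K(f)$, and hence of its completion. Any two complete extensions of a nonarchimedean field embed into a common one. So these $N$ automorphisms extend to embeddings $\sigma_a$ of $L$ into a sufficiently large $M\supset L$. Finally, $|\sigma_a(f)-\sigma_b(f)|=|e_a-e_b|>r$.
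\end{proof}

\subsection{A transfer principle}

In this subsection $T\to S$ is a map of strictly totally disconnected spaces, and $S'\to S$ and $T'\to T\times_SS'$ are v-covers by affinoid perfectoid spaces.

\begin{defn}
A \emph{constraint on $m$-tuples} consists of an integer $N\geq1$ and a pro-constructible subset $Z\subset|T^{N/S}\times(\BB^m)^N|$. A tuple $g'\in\OO^+(T')^m$ \emph{obeys} the constraint if $Z$ is disjoint from the image of
\[
T'^{N/S'}\to T^{N/S}\times(\BB^m)^N,\qquad
(t_1,\dots,t_N)\mapsto\bigl(\bar t_1,\dots,\bar t_N;\,g'(t_1),\dots,g'(t_N)\bigr),
\]
where $\bar t$ is the image of $t$ in $T$. Taking $S'=S$ and $T'=T$, we get the corresponding notion for tuples $g\in\OO^+(T)^m$.
\end{defn}

\begin{prop}\label{transfer}
If finitely many constraints are obeyed by some $g'\in\OO^+(T')^m$, then they are all obeyed by some $g\in\OO^+(T)^m$.
\end{prop}

\begin{proof}
Let $I=\OO^+(S')$ and $J=\OO^+(T')$, regarded as sets. Put $D=S\times\BB^I$ and $H=T\times\BB^I\times\BB^J$. Evaluating functions gives a commutative square of affinoid perfectoid spaces
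\[
\xymatrix{
T'\ar[r]\ar[d] & H\ar[d]\\
S'\ar[r] & D
}
\]
whose horizontal maps are quasicompact injections. The coordinates on $\BB^J$ indexed by the entries of $g'$ define maps $\gamma_N:H^{N/D}\to T^{N/S}\times(\BB^m)^N$.

Let $p_1,\dots,p_N:H^{N/D}\to H$ be the projections. By (R2), the subset $\bigcap_ap_a^{-1}(|T'|)$ is the image of $T'^{N/D}=T'^{N/S'}$. It is therefore disjoint from $\gamma_N^{-1}(Z)$ for each of the given constraints $(N,Z)$. Now $|T'|$ is the intersection of its quasicompact open neighborhoods in $H$. By compactness, one such neighborhood $\Omega$ satisfies
\begin{equation}\label{avoid}
\gamma_N^{-1}(Z)\cap\bigcap_{a=1}^Np_a^{-1}(\Omega)=\emptyset
\end{equation}
for all of the given constraints.

The projection $H\to T\times_SD$ is open. Indeed, this reduces to the case of finitely many coordinates, and the ball is universally open by \cite[Proposition 23.11, Theorem 24.1]{ECoD}. Let $\Omega_1\subset T\times_SD$ be the image of $\Omega$. Since $T'$ surjects onto $T\times_SS'$, the open set $\Omega_1$ contains the whole preimage of $|S'|\subset|D|$. The image in $|D|$ of the complement of $\Omega_1$ is thus a pro-constructible set disjoint from $|S'|$. By compactness again, there is an open neighborhood $\Omega_0$ of $S'$ in $D$ such that $T\times_S\Omega_0\subset\Omega_1$.

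The open set $\Omega_0$ surjects onto $S$, so by the next lemma there is a section $\sigma:S\to\Omega_0$. The pullback of $\Omega$ along $\sigma$ is an open subset of $T\times\BB^J$. It surjects onto $T$, by the choice of $\Omega_0$ and (R2). A second application of the lemma gives a section $\tau:T\to\Omega$ lying over $\sigma$.

Let $g$ consist of the coordinates of $\tau$ indexed by the entries of $g'$. Because $\tau$ lies over $\sigma$, it induces maps $T^{N/S}\to H^{N/D}$, and these land in $\bigcap_ap_a^{-1}(\Omega)$. By \eqref{avoid}, the tuple $g$ obeys the constraints.
\end{proof}

\begin{lem}
Let $Y$ be strictly totally disconnected and let $J$ be a set. Every open subset $\Omega\subset Y\times\BB^J$ which surjects onto $Y$ has a section.
\end{lem}

\begin{proof}
Let $Y_c=\Spa(C,C^+)$ be a component, and pick $\omega\in\Omega$ above its closed point. In $Y_c\times\BB^J$, the point $\omega$ has a rational neighborhood contained in $\Omega$, defined by finitely many inequalities $|h_i|\leq|h_0|\neq0$. After approximating the $h_i$ and raising them to a $p$-power, we may take them to be polynomials over $C$ in finitely many coordinates $z_j$.

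These inequalities, together with $|z_j|\leq1$, have a solution in the residue field of $\omega$, which is an extension of the valued field $(C,C^+)$. By Robinson's theorem \cite{Rob}, a nontrivially valued algebraically closed field is existentially closed in every valued extension. So there is a solution in $C$. Setting the remaining coordinates equal to zero gives a section over $Y_c$ which carries the closed point, and hence all of $Y_c$, into $\Omega$. Lift its coordinates to $\OO^+(Y)$. The resulting section of $Y\times\BB^J$ lands in $\Omega$ over a neighborhood of $Y_c$, and we conclude by patching.
\end{proof}

\section{Building quasi-pro-\'etale covers}

\subsection{Descent of diamonds}

We now prove Theorem \ref{technical}. Throughout this subsection we are in Scenario \ref{scenario}, and we put $B=A\cap B'$ and $U=U_B$. For $N\geq2$, define a pro-constructible set
\[
Q_N=\mathrm{image}\bigl(|T'^{N/U'}|\to|T^{N/S}|\bigr).
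\]
For $n\geq1$, let $Z_{N,n}\subset|T^{N/S}\times\BB^N|$ be the set of points above $Q_N$ at which the coordinates satisfy $|z_a-z_b|>|\varpi^{n+1}|$ for all $a\neq b$. This is a constraint on a single function. It can be imposed on any one entry of a tuple by pullback.

\begin{lem}\label{constraint}
Fix $n\geq1$.

\emph{i.} Every $g'\in B'^+$ obeys $Z_{N,n}$ for some $N$.

\emph{ii.} If $g\in A^+$ obeys $Z_{N,n}$ for some $N$, then $g\in B'+\varpi^nA'^+$.
\end{lem}

\begin{proof}
i. Consider the maps
\[
E=T'\times_TT'\xrightarrow{\ h\times h\ }P=U'\times_XU'\longrightarrow Y=U'\times_SS',
\]
where the second map is the identity on the first factor and the structure map $U'\to S'$ on the second. The spaces $E$ and $Y$ are affinoid perfectoid. The map $P\to Y$ is the pullback of $U'\to X'$ along $U'\times_SS'\to X\times_SS'$, so it is quasi-pro-\'etale. By Lemma \ref{finite}, the function $(w,t)\mapsto g'(t)$ on $E$ is $\varpi^{n+1}$-finite over $Y$. Let $N$ be an integer which witnesses this.

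Take a point of $T'^{N/S'}$ lying above $Q_N$. By (R2) it is the image of the closed point under a geometric point $(t_1,\dots,t_N):\Spa(C,C^+)\to T'^{N/S'}$ for which there exists $(w_1,\dots,w_N):\Spa(C,C^+)\to T'^{N/U'}$ with $\bar w_a=\bar t_a$ for all $a$. The $w_a$ have a common image in $U'$, and the $t_a$ have a common image in $S'$. So the $N$ points $(w_a,t_a)$ of $E$ have a common image in $Y$. Hence $g'(t_a)-g'(t_b)\in\varpi^{n+1}C^+$ for some $a\neq b$, as required.

ii. The hypothesis says that the pullback of $g$ to $T'$ is $\varpi^{n+1}$-finite over $U'$. Since $h$ is tight, Proposition \ref{rigidity} applies.
\end{proof}

\begin{prop}\label{correction}
For every $n\geq1$ we have $A^+\cap(B'+\varpi^nA'^+)=B^++\varpi^nA^+$.
\end{prop}

\begin{proof}
The right side is clearly contained in the left. Let $f_n$ belong to the left side, and choose $g'\in B'$ with $f_n-g'\in\varpi^nA'^+$. Then $g'\in B'^+$, and $g'$ obeys the constraint
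\[
\{|f_n-z|>|\varpi^n|\}\subset|T\times\BB^1|.
\]
By Lemma \ref{constraint}.i it also obeys $Z_{N,n+1}$ for some $N$. Proposition \ref{transfer} gives a function $f_{n+1}\in A^+$ which obeys both constraints. Using Lemma \ref{constraint}.ii, we get
\[
f_{n+1}-f_n\in\varpi^nA^+,\qquad f_{n+1}\in B'+\varpi^{n+1}A'^+.
\]
Repeating this step produces a Cauchy sequence $f_n,f_{n+1},\dots$ in $A^+$. Its limit is congruent to $f_n$ modulo $\varpi^nA^+$. The limit lies in $B'$, because $B'$ is closed in $A'$, and so it lies in $B^+$.
\end{proof}

The inclusion $B\subset B'$ gives a map $U'\to\Spa(B,B^+)$. It factors through $U$, as one checks on the v-cover $T'\to U'$.

\begin{prop}\label{separation}
The induced map $T'\times_{U'}T'\to T\times_UT$ is a v-cover.
\end{prop}

\begin{proof}
Both spaces are affinoid perfectoid, and $|T\times_UT|$ is a subset of $|T\times_ST|$. So we must show that a point $y\in|T\times_ST|$ outside $Q_2$ does not belong to $|T\times_UT|$. Write $\delta g=p_1^*g-p_2^*g$. It suffices to find $g\in B$ such that $\delta g$ does not vanish at $y$.

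Let $F\subset|T'\times_{S'}T'|$ be the preimage of $y$, which is pro-constructible. Since $y\notin Q_2$, the two maps to $U'$ differ at each point of $F$. Thus each point of $F$ lies in a constructible set $\{|\delta g'|>|\varpi^n|\}$ with $g'\in B'^+$ and $n\geq1$. By compactness there are $g'_1,\dots,g'_m\in B'^+$ and a single $n$ such that $F$ is covered by the sets $\{|\delta g'_k|>|\varpi^n|\}$.

In other words, $(g'_1,\dots,g'_m)$ obeys the constraint consisting of all points of $T^{2/S}\times(\BB^m)^2$ above $y$ at which $|z_{k,1}-z_{k,2}|\leq|\varpi^n|$ for every $k$. By Lemma \ref{constraint}.i, each $g'_k$ also obeys some $Z_{N_k,n}$. Apply Proposition \ref{transfer} to these $m+1$ constraints. We obtain $g_1,\dots,g_m\in A^+$, which lie in $B'+\varpi^nA'^+$ by Lemma \ref{constraint}.ii, such that
\[
|\delta g_k(y)|>|\varpi^n(y)|
\]
for some $k$. By Proposition \ref{correction}, we can move $g_k$ into $B^+$ by adding an element of $\varpi^nA^+$. This preserves the displayed inequality.
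\end{proof}

\begin{proof}[Proof of Theorem \ref{technical}]
The two maps $T\times_UT\rightrightarrows X$ become equal on $T'\times_{U'}T'$, since $T'\to X$ factors through $U'$. By Proposition \ref{separation} they are equal. So $T\to X$ descends to a map $U\to X$ over $S$.

The quasi-pro-\'etale map $U'\to X'$ now factors as
\[
U'\to U\times_SS'\to X',
\]
as one checks on $T'$. The first arrow is surjective, because $T'\to T\times_SS'\to U\times_SS'$ is. By the next lemma, the second arrow is quasi-pro-\'etale. It is the base change of the separated map $U\to X$ along the v-cover $X'\to X$, so $U\to X$ is quasi-pro-\'etale by (R5).
\end{proof}

\begin{lem}
Let $U'\to Z\to Y$ be maps of small v-sheaves over an affinoid perfectoid space $S$. Assume that $U'$ is affinoid perfectoid, $Z$ is a separated spatial diamond, $U'\to Z$ is surjective, and $U'\to Y$ is quasi-pro-\'etale. Then $Z\to Y$ is quasi-pro-\'etale.
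\end{lem}

\begin{proof}
Let $W\to Y$ be a map from a strictly totally disconnected space. Put $P=U'\times_YW$ and $V=Z\times_YW$. We must show that $V$ is pro-\'etale over $W$. Here $P$ is a perfectoid space, separated and pro-\'etale over $W$, and $P\to V$ is a qcqs surjection. Moreover $V$ is a subsheaf of the spatial diamond $Z\times_SW$. It need not be quasicompact, since $Y$ need not be quasiseparated.

We first check that $V$ is locally spatial. The diamond $P\times_VP=P\times_{Z\times_SW}P$ is locally spatial, and its projections to $P$ are quasicompact. Its image in $|P|\times|P|$ is therefore a pro-constructible equivalence relation on a quasiseparated locally spectral space, with quasicompact generalizing projections. In this situation, \cite[Lemma 2.7]{ECoD} says that every quasicompact open of $P$ is contained in an invariant open $P_1$, which is in turn contained in a quasicompact open $P_2$. Let $V_1\subset V_2$ be the images of $P_1$ and $P_2$ in $V$. Then $V_1$ is open in $V$, and $V_2$ is a spatial diamond by (R3). So $V_1$ is locally spatial, and such opens cover $V$.

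By (R6) we may now assume that $W=\Spa C$. Let $V_0\subset V$ be a spatial open. Its preimage in $P$ is $P_0=\underline{\Sigma}\times W$ for a profinite set $\Sigma$. The quasicompact subsheaf $P_0\times_{V_0}P_0$ of $P_0\times_WP_0$ corresponds to a closed equivalence relation $R\subset\Sigma\times\Sigma$. The space $|V_0|=\Sigma/R$ is Hausdorff and spectral, hence profinite. Thus $V_0=\underline{\Sigma/R}\times W$, which is pro-\'etale over $W$.
\end{proof}

\subsection{The pointwise criterion}\label{secpointwise}

We turn to Theorem \ref{pointwise}. In view of (R4), part i.\ follows from the next statement.

\begin{prop}
Let $X$ be as in Theorem \ref{pointwise}.i, and let $T=\Spa(A,A^+)\to X$ be a map from a strictly totally disconnected space. There is a subring $B\subset A$ as in Construction \ref{subring} such that $T\to X$ factors through a quasi-pro-\'etale map $U_B\to X$.
\end{prop}

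\begin{proof}
Let $c\in\pi_0T$. By hypothesis there is a quasi-pro-\'etale map $U_1\to X$, with $U_1$ strictly totally disconnected, such that the pro-\'etale map $U_1\times_XT_c\to T_c$ hits the closed point. As $T_c$ is a geometric point, this map has a section. Lemma \ref{tight}.i now gives a factorization
\[
T_c=\Spa(L_c,L_c^+)\to U_c=\Spa(K_c,K_c^+)\to X
\]
into a surjection followed by a quasi-pro-\'etale map. Fix a pseudouniformizer $\varpi\in A$, and normalize the absolute value on each $L_c$ by $|\varpi|=1/2$. For $f\in A$, let $f(c)$ be its image in $L_c$ and put $\rho_c(f)=\dist(f(c),K_c)$. We take
\[
B=\{f\in A:\ f(c)\in K_c\text{ for all }c\}.
\]
This is a closed perfect subring of $A$ which contains all the idempotents.

\emph{Step 1: if $f(c)\in K_c$ and $n\geq1$, then $\rho_{c'}(f)\leq2^{-n}$ for all $c'$ near $c$.} Since $X$ is quasiseparated, $T\times_XT_c$ is quasicompact. Apply Lemma \ref{finite} to $T\times_XT_c\to T\times_XU_c\to T$. It shows that $f(c)$, pulled back from the second factor, is $\varpi^n$-finite over $T$. Let $N$ be an integer which witnesses this.

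Index the factors of the quasicompact sheaf $T^{(N+1)/X}$ by $0,\dots,N$. Let $Z$ be the closed subset where $|p_a^*f-p_b^*f|>|p_0^*\varpi^n|$ for all $1\leq a<b\leq N$. Its image in $(\pi_0T)^N$ under the last $N$ projections is compact and does not contain $(c,\dots,c)$. So this image does not contain $(c',\dots,c')$ for $c'$ near $c$. If $\rho_{c'}(f)>2^{-n}$ for such a $c'$, then Lemma \ref{perturb} applies to $K_{c'}\subset L_{c'}$ with $r=2^{-n}$. The inclusion $L_{c'}\to M$ and the embeddings $\sigma_1,\dots,\sigma_N$ define a point of $Z$ above $(c',\dots,c')$, which is a contradiction.

\emph{Step 2: each map $B\to K_c$ has dense image.} Suppose that $f\in A$ satisfies $\rho_c(f)<2^{-n}$ for all $c$. For each $c$, surjectivity of $A^+\to L_c^+$ gives an element of $f+\varpi^nA^+$ whose value at $c$ lies in $K_c$. By Step 1 and patching, there is some $g\in f+\varpi^nA^+$ with $\rho_c(g)<2^{-n-1}$ for all $c$. Iterating and passing to the limit, we find that $f\in B+\varpi^nA^+$.

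Now let $k\in K_c$ and $n\geq1$. Lift $k$ to $A$, and multiply by the idempotent of a small neighborhood of $c$. By Step 1 the product satisfies the hypothesis of the previous paragraph. Hence some element of $B$ is congruent to $k$ modulo $\varpi^nL_c^+$.

\emph{Step 3: the map $T\to X$ factors through $U_B$.} By Step 2, for each $c$ there is some $g\in B$ with $0<|g(c)|<1$. For large $j$, the inequalities $|\varpi^j|\leq|g|$ and $|g^j|\leq|\varpi|$ hold on $T_c$, hence near $T_c$. Patching gives a pseudouniformizer of $A$ lying in $B$. Its inverse is also in $B$, since the $K_c$ are fields. So $U=U_B$ is defined.

The idempotents give a map $U\to\underline{\pi_0T}$, whose fiber at $c$ is the image of $T_c$. By Step 2 the map $U_c\to\Spa(B,B^+)$ is an injection, so this fiber is $U_c$. It follows that every geometric point of $T\times_UT$ lies in some $T_c\times_{U_c}T_c$, and hence in $T\times_XT$. The injection $T\times_XT\to T\times T$ is quasicompact, because its source is quasicompact and its target is quasiseparated. Therefore $T\times_UT\subset T\times_XT$ by (R2), and we get a map $U\to X$.

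\emph{Step 4: the map $U\to X$ is quasi-pro-\'etale.} Let $W\to X$ be a map from a strictly totally disconnected space. Then $V=U\times_XW$ is a quasicompact subsheaf of the quasiseparated perfectoid space $\Spa(B,B^+)\times W$, so it is a spatial diamond. By (R6) we may assume that $W=\Spa C$. The fibers of $V\to\underline{\pi_0T}$ are the spaces $U_c\times_XW$, and each of these is the product of $W$ with a profinite set. Consequently the qcqs map $V\to\underline{\pi_0V}\times W$ is bijective on geometric points. It is an isomorphism by (R2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{pointwise}.ii]
The hypotheses are stable under base change by (R2). By (R4) it is enough to show that $X$ is a diamond when $Y$ is strictly totally disconnected. In this case $X$ is a quasiseparated small v-sheaf. For $c\in\pi_0Y$, choose a geometric point $y\to Y$ which hits the closed point of $Y_c$ and over which $X$ becomes a diamond. Then $y\to Y_c$ is a v-cover, so $X\times_YY_c$ is a diamond by Theorem \ref{mainthm}(1). The maps $X\times_YY_c\to X$ are quasi-pro-\'etale and their images cover $|X|$. So part i.\ applies.
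\end{proof}

\begin{warn}\label{nonqs}
Theorem \ref{pointwise} is false for sheaves and maps which are not quasiseparated. Let $C\subsetneq L$ be complete algebraically closed fields, and let $\Sigma$ be an infinite profinite set. Put $S=\underline{\Sigma}\times\Spa C$ and $T=\underline{\Sigma}\times\Spa L$. For a finite subset $F\subset\Sigma$, let $R_F\subset T\times_ST$ be the union of the diagonal and the fibers over $F$. Let $X$ be the quotient of $T$ by the equivalence relation $\bigcup_FR_F$. The fiber of $X$ over each $c\in\Sigma$ is $\Spa C$, and it is quasi-pro-\'etale over $X$.

Suppose that $X$ were a diamond. Choose a v-cover $\widetilde T\to T$ and a factorization $\widetilde T\to U\to X$ as in Lemma \ref{tight}.ii. By quasicompactness, $\widetilde T\times_U\widetilde T$ maps into some $R_F$. On the other hand, each component of $U$ is pro-\'etale over a fiber of $X$, so it equals $\Spa C$. Hence the image of $\widetilde T\times_U\widetilde T$ contains $T_c\times_{\Spa C}T_c$ for every $c$. For $c\notin F$ this fiber would lie in the diagonal, contradicting Lemma \ref{perturb}.
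\end{warn}

\section{Descending finiteness conditions}

\subsection{Topological generators}

Let $M$ be a complete algebraically closed nonarchimedean field. For subsets or elements $\Sigma_1,\Sigma_2,\dots$ of $M$, let $\cl(\Sigma_1,\Sigma_2,\dots)$ be the smallest closed algebraically closed subfield containing them. It is the closure of the set of elements algebraic over the field they generate. We give $M^n$ the maximum norm. This subsection is devoted to the following result.

\begin{prop}\label{generators}
Let $C,K,C'$ be closed, algebraically closed, nontrivially valued subfields of $M$, with $C\subset K\cap C'$. Assume that the absolute value of $M$ induces the tensor product norm on $K\otimes_CC'$. If $M=\cl(C',t_1,\dots,t_d)$ for some $t_i\in M$, then $K=\cl(C,s_1,\dots,s_d)$ for some $s_i\in K$.
\end{prop}

We keep these hypotheses until the end of the subsection. For a polynomial $P$ in $n$ variables, define polynomials $P_\alpha$ by $P(x+y)=\sum_\alpha P_\alpha(x)y^\alpha$. Our basic tool is the following standard criterion, which is valid over any algebraically closed nonarchimedean field.

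\begin{lem}\label{zeros}
Let $x\in M^n$ and $\epsilon>0$. A polynomial $P$ over $M$ is nonzero and has a zero at distance less than $\epsilon$ from $x$ if and only if
\begin{equation}\label{newton}
|P(x)|<\max_{\alpha\neq0}|P_\alpha(x)|\,\epsilon^{|\alpha|}.
\end{equation}
\end{lem}

\begin{proof}
If $P\neq0$ and $P(x+y)=0$ with $|y|<\epsilon$, then $P$ is nonconstant, and \eqref{newton} follows from the ultrametric inequality. Conversely, suppose that $|P(x)|<|P_\alpha(x)|\epsilon^k$ with $k=|\alpha|\geq1$. Since the residue field is infinite, there is some $v\in\OO_M^n$ such that the polynomial $P(x+uv)=\sum a_ju^j$ has $|a_k|\geq|P_\alpha(x)|$. Then $|a_0|<|a_k|\epsilon^k$, so this polynomial has a root $u$ with $|u|<\epsilon$.
\end{proof}

\begin{lem}\label{relations}
\emph{i.} If $C\subset F\subset K$ is closed and algebraically closed, then $K\cap\cl(F,C')=F$.

\emph{ii.} The tuples which are algebraically dependent over $C$ are dense in $K^{d+1}$.
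\end{lem}

\begin{proof}
Let $F$ be as in i.\ and let $x\in K^n$. Suppose that a polynomial $P$ with coefficients in $F\otimes_CC'\subset M$ satisfies \eqref{newton}. We claim that some polynomial over $F$ does too.

Choose $0<\theta<1$ such that \eqref{newton} remains true when its right side is multiplied by $\theta$. Every finite-dimensional $C$-subspace of $C'$ has a $\theta$-orthogonal basis \cite[\S 2.6]{BGR}. So we can write $P=\sum_ie_iP^{(i)}$, where the $P^{(i)}$ are polynomials over $F$ and the $e_i\in C'$ satisfy
\[
\Bigl|\sum_iy_ie_i\Bigr|\geq\theta\max_i|y_i||e_i|
\]
for all $y_i\in C$. The same inequality holds for $y_i\in K$, because the norm on $K\otimes_CC'$ is the tensor product norm.\footnote{The coordinate functionals on the span of the $e_i$ extend to any larger finite-dimensional subspace of $C'$ with an arbitrarily small increase in norm. Apply them to any expression of $\sum y_i\otimes e_i$ as a sum of pure tensors.} It follows that
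\[
\max_i|e_i||P^{(i)}(x)|\leq\theta^{-1}|P(x)|<\max_i\max_{\alpha\neq0}|e_i||P^{(i)}_\alpha(x)|\,\epsilon^{|\alpha|}.
\]
For an index $i$ attaining the last maximum, $P^{(i)}$ satisfies \eqref{newton}. This proves the claim.

An element $x\in K\cap\cl(F,C')$ is a limit of roots of nonzero polynomials over $F\otimes_CC'$. By the claim and Lemma \ref{zeros}, it is a limit of roots of nonzero polynomials over $F$, so $x\in F$. This gives i. Since $M=\cl(C',t_1,\dots,t_d)$, any $x\in K^{d+1}$ is a limit of tuples in $M^{d+1}$ which are algebraically dependent over $C'$. The claim with $F=C$, followed by Lemma \ref{zeros} over $K$, gives ii.
\end{proof}

\begin{lem}\label{onevariable}
Let $C\subset F_1\subset F_2\subset M$ be closed algebraically closed subfields, and let $t\in M$. If $\dist(t,F_1)=\dist(t,F_2)$, then $\cl(F_1,t)\cap F_2=F_1$.
\end{lem}

\begin{proof}
Let $r$ be the common distance, which we may assume is positive. Given $\eta>0$ and finitely many $b_j\in F_2$, we can find $a\in F_1$ such that $|t-a|$ is less than $(1+\eta)r$ and differs from every $|t-b_j|$. Indeed, take $a_0\in F_1$ with $|t-a_0|<(1+\eta)r$, and add to it an element of $F_1$ whose absolute value lies strictly between these two numbers and avoids the $|t-b_j|$. Since $|t-b_j|\geq r$, we then have
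\[
|t-b_j|\leq|a-b_j|\leq(1+\eta)|t-b_j|.
\]
Factoring into linear terms, we see that for any finite set of polynomials $h$ over $F_2$ there is some $a\in F_1$ with each $|h(a)|$ as close to $|h(t)|$ as we wish.

Now let $x\in\cl(F_1,t)\cap F_2$ and $\epsilon>0$. There is a polynomial $P$ in two variables over $F_1$ such that $P(t,-)$ is nonzero and has a root at distance less than $\epsilon$ from $x$. The corresponding strict inequality \eqref{newton} involves the values at $t$ of finitely many polynomials over $F_2$. So it also holds for $P(a,-)$, for a suitable $a\in F_1$. The roots of $P(a,-)$ lie in $F_1$, and therefore $\dist(x,F_1)<\epsilon$.
\end{proof}

\begin{lem}\label{countable}
We have $K=\cl(C,\Sigma)$ for a countable subset $\Sigma\subset K$.
\end{lem}

\begin{proof}
Otherwise, adjoining one element at a time gives a strictly increasing chain $(F_\beta)_{\beta<\omega_1}$ of closed algebraically closed fields between $C$ and $K$. For $0\leq i\leq d$, put $F_\beta^i=\cl(F_\beta,C',t_1,\dots,t_i)$. The real-valued functions $\beta\mapsto\dist(t_i,F_\beta^{i-1})$ on $\omega_1$ are nonincreasing, so they are eventually constant. Choose $\beta<\gamma$ in the range where all of them are constant. Lemma \ref{onevariable} gives
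\[
F_\beta^i\cap F_\gamma^{i-1}=F_\beta^{i-1}\qquad(1\leq i\leq d).
\]
As $F_\beta^d=M=F_\gamma^d$, descending induction on $i$ shows that $F_\beta^0=F_\gamma^0$. By Lemma \ref{relations}.i we get $F_\beta=F_\gamma$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{generators}]
For $x\in K$ and $\epsilon>0$, put
\[
G(x,\epsilon)=\{s\in K^d:\ \dist(x,\cl(C,s))<\epsilon\}.
\]
By Lemma \ref{zeros}, $s$ belongs to this set exactly when there is a polynomial $P$ in $d+1$ variables over $C$ such that $P(s,-)$ satisfies \eqref{newton} at $x$. For fixed $P$ this is an open condition on $s$. So $G(x,\epsilon)$ is open.

It is also dense. Given $s\in K^d$, Lemma \ref{relations}.ii provides $(s',x')$ arbitrarily close to $(s,x)$ and algebraically dependent over $C$. We may assume that $|x-x'|<\epsilon$. If $x'$ is algebraic over $C(s')$, then $s'\in G(x,\epsilon)$. If not, then $s'$ is itself algebraically dependent, so some $s'_i$ is algebraic over the field generated by $C$ and the other entries. Replace $s'_i$ by $s'_i+\lambda x'$ with $\lambda\in C^\times$ small. Then $x'$ is algebraic over the field generated by $C$ and the new tuple, so the new tuple lies in $G(x,\epsilon)$.

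Let $\Sigma$ be as in Lemma \ref{countable}. By the Baire category theorem in the complete metric space $K^d$, some $s$ belongs to $G(x,1/j)$ for all $x\in\Sigma$ and $j\geq1$. Then $\Sigma\subset\cl(C,s)$, so $K=\cl(C,s)$.
\end{proof}

\subsection{Endgame}\label{endgame}

We now prove parts (2)--(5) of Theorem \ref{mainthm}. All of the properties are stable under base change \cite{ECoD}, so only descent is at issue. Let $f:X\to Y$ be a map whose base change $f'$ along a v-cover $Y'\to Y$ has the property in question. In each case, part (1) tells us that $f$ is representable in diamonds.

\emph{Proof of (2).} By (R5) the map $f$ is quasiseparated, and it is quasicompact if $f'$ is. According to \cite[Proposition 13.4(v)]{ECoD}, a quasiseparated map which is representable in diamonds, and v-locally representable in locally spatial diamonds, is representable in locally spatial diamonds. Such a map is representable in spatial diamonds exactly when it is qcqs.

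\emph{Proof of (3).} We recall the definitions from \cite[\S 21]{ECoD}. For an extension $K/C$ of complete algebraically closed nonarchimedean fields, $\trc(K/C)$ is the least $n$, possibly infinite, such that $K=\cl(C,s_1,\dots,s_n)$ for some $s_i\in K$. The inequality $\dimtrg f\leq d$ means that for every map $\Spa C\to Y$ and every quasi-pro-\'etale map $\Spa K\to X\times_Y\Spa C$, the field $K$ has an extension $M$ with $\trc(M/C)\leq d$.

Given such $C$ and $K$, choose a complete algebraically closed extension $C'/C$ such that $\Spa C'\to Y$ lifts to $Y'$. Since $C$ is algebraically closed, the tensor product norm on $K\otimes_CC'$ is multiplicative (\cite[Corollaire 3.14]{Poi}, \cite{BY15}). It therefore defines a rank one point of $\Spa K\times_{\Spa C}\Spa C'$. Let $K'$ be a completed algebraic closure of the residue field at this point. The composite
\[
\Spa K'\to\Spa K\times_{\Spa C}\Spa C'\to X\times_Y\Spa C'
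\]
is quasi-pro-\'etale. As $\dimtrg f'\leq d$, there is an extension $M$ of $K'$ with $\trc(M/C')\leq d$. Proposition \ref{generators} now gives $\trc(K/C)\leq d$.

\emph{Proof of (4).} By (R5) the map $f$ is compactifiable. In particular it is separated, so by (2) it is representable in locally spatial diamonds. It remains to check that $V\to Z$ has finite $\dimtrg$ whenever $Z\to Y$ is a map from a spatial diamond and $V\subset X\times_YZ$ is a quasicompact open. Choose a v-cover $S'\to Z$, with $S'$ affinoid perfectoid, such that $S'\to Y$ lifts to $Y'$. Then $V\times_ZS'\to S'$ has finite $\dimtrg$ by the hypothesis on $f'$, and we apply (3).

\emph{Proof of (5).} By definition an $\ell$-cohomologically smooth map has property (4), so $f$ has property (4) as well. Among maps with this property, $\ell$-cohomological smoothness is v-local on the target by \cite[Proposition 23.15]{ECoD}. \qed

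\begin{warn}\label{doubled}
Without quasiseparatedness, local spatiality does not even descend along finite \'etale covers. Let $K'/K$ be a quadratic extension of perfectoid fields. Take the perfectoid unit disc over $K$ with its origin doubled, and twist it by letting $\mathrm{Gal}(K'/K)$ exchange the two origins. The resulting diamond $X$ becomes a perfectoid space over $K'$. It has a single point above the origin, and each open neighborhood of this point pulls back to an open set containing both origins. Such an open set is not quasiseparated, since small discs about the two origins meet in a punctured disc. So $X$ is not locally spatial.
\end{warn}

\subsection{Quotients by smooth groupoids}

Finally we prove Corollary \ref{groupoids}. By \cite[Definition IV.1.1]{FS}, a small v-stack $X$ is Artin if its diagonal is representable in locally spatial diamonds and it admits a separated, cohomologically smooth surjection $U\to X$ from a locally spatial diamond. In that case $X$ is the quotient of the groupoid $U\times_XU\rightrightarrows U$, which is of the required kind.

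Conversely, let $s,t:R\to U$ be a groupoid as in the corollary, and put $X=[U/R]$. We have cartesian squares
\[
\vcenter{\xymatrix{R\ar[r]^{t}\ar[d]_{s} & U\ar[d]\\ U\ar[r] & X}}
\qquad\text{and}\qquad
\vcenter{\xymatrix{R\ar[r]\ar[d]_{(s,t)} & X\ar[d]^{\Delta}\\ U\times U\ar[r] & X\times X}}
\]
whose lower arrows are v-covers. Applying Theorem \ref{mainthm}(5) to the first square shows that $U\to X$ is separated and cohomologically smooth. In the second square, $(s,t)$ is a map of locally spatial diamonds, so it is representable in locally spatial diamonds by (R3). It is separated because $s$ is. By Theorem \ref{mainthm}(2), the diagonal $\Delta$ is representable in locally spatial diamonds. Hence $X$ is Artin. \qed

\end{document}
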